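\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\db}{\bar\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gr}{Gr}

\title{\bf The nonabelian Hodge correspondence on measured laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Through the work of Gromov and of Corlette and Zimmer, harmonic map methods apply to measurable cocycles and to foliations with an invariant transverse measure. We supply the Higgs bundle half of this theory. On a measured K\"ahler lamination of any dimension, the heat flow on a Higgs bundle with vanishing second Chern character converges to a harmonic bundle whenever the Donaldson functional is bounded below. This yields a Corlette--Simpson correspondence. As an application we extend Simpson's ubiquity theorem: every square-integrable cocycle of a K\"ahler group deforms, in distribution, to a random variation of Hodge structure.
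\end{abstract}

\section{Introduction}

This paper concerns the problem of extending nonabelian Hodge theory from representations of K\"ahler groups to measurable cocycles. On a compact K\"ahler manifold $X$, a semisimple flat bundle has a harmonic metric by Corlette \cite{C} and Donaldson \cite{D2}, and this metric defines a Higgs bundle. The inverse construction is due to Hitchin \cite{H} on curves and to Simpson \cite{S1,S2} in general, building on \cite{D1,UY}. The inverse construction is what allows one to rescale the Higgs field. It leads to Simpson's ubiquity theorem: every representation of $\pi_1(X)$ can be deformed to a variation of Hodge structure.

Suppose now that $\Gamma=\pi_1(X)$ acts on a standard probability space $(\Omega,\mu)$, preserving $\mu$. A measurable cocycle $c:\Gamma\times\Omega\to GL_r(\C)$ is the same as a bundle on the suspension $(\tilde X\times\Omega)/\Gamma$ which is flat along the leaves. We call $c$ square-integrable if $\log\|c(\gamma,\cdot)^{\pm1}\|\in L^2(\Omega)$ for all $\gamma$. The derivative cocycle of a smooth volume preserving action on a compact manifold is an example. Gromov \cite{G} developed harmonic and pluriharmonic maps on measured foliations, and Corlette and Zimmer \cite{CZ} used foliated harmonic maps to prove superrigidity for cocycles. In a related direction, Pridham \cite{P} studied local systems of Hilbert spaces equipped with a pluriharmonic metric. To our knowledge, neither the passage from Higgs bundles back to cocycles nor the ubiquity theorem has been available. The obstacle is the lack of compactness transverse to the leaves. There is no Rellich lemma, and the leafwise Laplacian usually has no spectral gap.

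We work on a compact K\"ahler lamination $Y$ of complex leaf dimension $n$, with an invariant transverse measure. Bundles have a fixed rank $r$ and are only measurable transversally. A \emph{pair} is a Hermitian bundle with a leafwise unitary connection $A$ and a Hermitian one-form $\psi=\theta+\theta^*$ with values in its endomorphisms, where $\theta$ has type $(1,0)$. We put
\[
D=d_A+\psi,\qquad D''=\db_A+\theta .
\]
A metric on a flat bundle $(E,D)$, or on a Higgs bundle $(E,D'')$, determines a pair. Its energy is $\|\psi\|^2$, where $\|\cdot\|$ is the norm of $L^2(Y)$. We compare pairs by
\[
\dist(P_1,P_2)=\inf_u\|D_1-u^{-1}D_2u\|,
\]
where $u$ runs over unitary isomorphisms of class $W^{1,2}_{loc}$ along the leaves. A \emph{harmonic bundle} is a leafwise smooth pair of finite energy with $D^2=0$ and $(D'')^2=0$. Let $\cH$ be the space of harmonic bundles, with those at distance zero identified.

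A Higgs bundle with a metric $h_0$ is called \emph{admissible} if $\theta$ and the curvature $G=D^2$ lie in $L^2(Y)$, and
\begin{equation}\label{ch2}
\int_Y\tr(G\wedge G)\wedge\omega^{n-2}=0 .
\end{equation}
Condition \eqref{ch2} is omitted if $n=1$. We call it \emph{semi-stable} if its Donaldson functional $M$ (Definition \ref{defM}) is bounded below. For a holomorphic bundle on a compact K\"ahler manifold, such a lower bound is equivalent to slope semi-stability \cite{K,J}. Our main result is the following.

\begin{theorem}\label{main}
Let $Y$ be a compact K\"ahler lamination with an invariant transverse measure.
\begin{enumerate}
\item[(i)] Let $(E,D)$ be a flat bundle with a metric of finite energy. Every energy minimizing sequence of metrics converges in $\dist$ to the same point $\Gr(E,D)$ of $\cH$.
\item[(ii)] Let $(E,D'',h_0)$ be an admissible semi-stable Higgs bundle. The Donaldson heat flow exists for all time and converges in $\dist$ to a point $\Gr(E,D'',h_0)$ of $\cH$. Every minimizing sequence for $M$ has the same limit.
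\item[(iii)] The flat bundle and the Higgs bundle underlying a harmonic bundle $P$ satisfy these hypotheses, and both have limit $P$.
\end{enumerate}
\end{theorem}

Call two objects of the same kind S-equivalent if the distance between their minimizing sequences tends to zero. Theorem \ref{main} identifies the S-equivalence classes of both kinds with $\cH$, and so puts them in bijection. If $Y$ is a compact K\"ahler manifold, then $\cH$ is the usual set of isomorphism classes of harmonic bundles.

We can now rescale Higgs fields. For a pair $P$, let $e^{i\beta}P$ be the pair with $\theta$ replaced by $e^{i\beta}\theta$. On a suspension, a harmonic bundle gives a harmonic bundle on $\tilde X$ for almost every point of $\Omega$. We call the distribution of this random harmonic bundle its \emph{law}.

\begin{theorem}\label{ubiq}
Let $P=(E,\db+\theta,h_0)$ be a harmonic bundle on $Y$. For every $t>0$ the Higgs bundle $(E,\db+t\theta,h_0)$ is admissible and semi-stable. The limits $P_t=\Gr(E,\db+t\theta,h_0)$ form a continuous path in $\cH$ with $P_1=P$. Their energy is nondecreasing in $t$, and for every $\beta$
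\[
\dist(P_t,e^{i\beta}P_t)\longrightarrow0\qquad\text{as }t\to0 .
\]
If $Y$ is a suspension, the laws of $P_t$ for $t\le1$ are tight, and each limit law as $t\to0$ is concentrated on polarized complex variations of Hodge structure on $\tilde X$.
\end{theorem}

A square-integrable cocycle $c$ has a metric of finite energy, so Theorem \ref{ubiq} applies to $P=\Gr(c)$. This is the ubiquity theorem for cocycles.

The proof replaces compactness by an exact formula. The second difference of the Donaldson functional along a geodesic equals the squared $L^2$ distance between the pairs at its two ends. Minimizing sequences are therefore Cauchy modulo unitary gauge, even when the metrics diverge. Convexity is used in a similar way for harmonic maps by Korevaar and Schoen \cite{KS}. We construct the heat flow on the noncompact leaves and show that it is minimizing. The Chern--Weil formula then forces its curvature to tend to zero in $L^2$, and this lets us build flat frames for the limit. The same second difference formula, with $t$ as an extra variable, gives Theorem \ref{ubiq}.

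There are two limitations. First, our semi-stability condition is analytic. It cannot be replaced by the slope inequality, even in rank one (Example \ref{ex}). Second, the end of the deformation in Theorem \ref{ubiq} is reached only in law and along subsequences. We do not prove that the limit law is unique.

Section 2 sets up the notation and the local identities. Section 3 contains the convergence results and the proof of Theorem \ref{main}. In Section 4 we prove Theorem \ref{ubiq}, and deduce that local minima of the energy are variations of Hodge structure.

\section{Background}

The lamination $Y$ is covered by finitely many flow boxes $U_a\times T_a$. Each $U_a$ is a ball in $\C^n$, and the closure of each box lies in a larger one. The transition maps are holomorphic along the plaques. The leaves carry a K\"ahler form $\omega$ whose leafwise derivatives are continuous on $Y$. In particular the leaves are complete and have uniformly bounded geometry. The leafwise volume $dv$ and the transverse measure define a finite measure on $Y$, and we freely discard null sets of leaves. Every measure preserving action has a compact model, so suspensions are included.

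Fix smaller concentric balls $U_a'$ such that the boxes $U'_a\times T_a$ still cover $Y$. Fix functions $\chi_a$ supported in them, with bounded leafwise derivatives and $\sum\chi_a^4=1$. All derivatives below are taken along leaves, and $\Delta=\dv\nabla$. Metrics on Higgs bundles are leafwise smooth. Metrics on flat bundles are only required to be continuous and $W^{1,2}_{loc}$ along leaves, so we allow pairs with $L^2_{loc}$ coefficients.

\begin{lemma}\label{stokes}
Let $f$ be a function on $Y$ which is bounded below by an integrable function. Suppose that on the leaves
\[
f=\dv V,\qquad\text{or}\qquad f=\Delta V,\qquad\text{or}\qquad f\,dv=\partial\db V\wedge\omega^{n-2},
\]
where $|V|\in L^1(Y)$. Then $f$ is integrable and $\int_Yf=0$.
\end{lemma}

\begin{proof}
Integrate $\chi_a^4f$ over a plaque and move the derivatives onto $\chi_a^4$. The result is bounded by $C\int_{U_a}|V|$, which is integrable over $T_a$. Hence $f$ is integrable. The sum over $a$ of the total integrals vanishes, because $\sum\chi_a^4$ is constant.
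\end{proof}

We next compare two metrics. Let $\DD=D$ and $\kappa=1$ for a flat bundle, and let $\DD=D''$ and $\kappa=2$ for a Higgs bundle. The constant is explained by the identity
\[
|D_1-D_2|^2=2|D_1''-D_2''|^2
\]
for two pairs on the same Hermitian bundle. Let $h'=he^s$, and let $h_u=he^{us}$ be the geodesic from $h$ to $h'$. The function $|s|$ is the fibrewise distance from $h$ to $h'$ in $GL_r(\C)/U(r)$. At a point, choose an $h$-orthonormal eigenbasis of $s$, with eigenvalues $\lambda_i$. Then $\ad s$ multiplies the $(i,j)$ entry of a matrix by $x=\lambda_i-\lambda_j$.

The map $e^{s/2}:(E,h')\to(E,h)$ is unitary, and it carries $\DD$ to
\[
e^{s/2}\,\DD\,e^{-s/2}=\DD-\Phi(\ad s)\DD s,\qquad \Phi(x)=\frac{e^{x/2}-1}{x}.
\]
We define functions $\delta$ and $Q$ on $Y$ by
\[
\delta(h,h')^2=\kappa\,|\Phi(\ad s)\DD s|^2,\qquad
Q(h,h_u)=\kappa\sum_{i,j}\frac{e^{ux}-ux-1}{x^2}\,|(\DD s)_{ij}|^2 .
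\]
Thus the pairs defined by $h$ and $h'$ are at distance at most $\|\delta(h,h')\|$. The function $Q(h,h_u)$ is nonnegative and convex in $u$, with second derivative $\kappa|\DD s|^2_{h_u}$. Since
\[
(e^x-x-1)-2(e^{x/2}-x/2-1)=(e^{x/2}-1)^2,
\]
we have the basic identity
\begin{equation}\label{basic}
Q(h,h')-2Q(h,h_{1/2})=\delta(h,h')^2 .
\end{equation}
In particular $\delta^2\le Q$. Also $\delta(h,h_u)\le\delta(h,h')$ for $0\le u\le1$.

Consider first a flat bundle, and transport the pair of $h_u$ to $(E,h)$ by $e^{us/2}$. Then $\partial_u\psi=-\frac12d_As$ and $\partial_uA=-\frac12[\psi,s]$. It follows that
\[
\partial_u|\psi|^2=-\langle\psi,d_As\rangle,\qquad
\partial_u^2|\psi|^2=\tfrac12\big(|d_As|^2+|[\psi,s]|^2\big)=\tfrac12|Ds|^2_{h_u}.
\]
Integrating twice gives
\begin{equation}\label{flat}
2|\psi_{h_u}|^2=2|\psi_h|^2-2u\langle\psi_h,d_As\rangle+Q(h,h_u).
\end{equation}
A metric is called harmonic if $d_A^*\psi=0$.

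The flat bundle of a square-integrable cocycle has a metric of finite energy. Indeed, choose $\rho\in C_c^\infty(\tilde X)$ with $\rho\ge0$ and $\sum_\gamma\rho(\gamma z)=1$. Over $(z,\xi)\in\tilde X\times\Omega$, take the barycenter of the metrics $c(\gamma,\xi)^*c(\gamma,\xi)$ with weights $\rho(\gamma z)$. This metric is equivariant. On a compact fundamental domain, its Lipschitz constant is bounded by a multiple of the diameter of a fixed finite set of these metrics, and that diameter is in $L^2(\Omega)$.

Now consider a Higgs bundle. Write $K=2i\Lambda G$. We use the following local facts from \cite[\S3 and \S6]{S1}. First,
\begin{equation}\label{CW}
\tr(G\wedge G)\wedge\frac{\omega^{n-2}}{(n-2)!}=\big(|G|^2-\tfrac14|K|^2\big)\,dv ,
\end{equation}
where the right side vanishes if $n=1$. Second, along a path of metrics with $k=h^{-1}\partial_th$,
\begin{equation}\label{trans}
\partial_t\tr(G\wedge G)=2\,\db\partial\tr(kG).
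\end{equation}
Third, $\theta$ is a $D''$-closed section of $\operatorname{End}E\otimes\Omega^1$, so the Bochner formula gives
\begin{equation}\label{bochner}
\Delta|\theta|^2\ge C^{-1}|[\theta,\theta^*]|^2-C(1+|K|)|\theta|^2 .
\end{equation}
Finally, the Donaldson heat flow is the equation $h^{-1}\partial_th=-K$. Along it, $|K|$ is a subsolution of the heat equation. If $h$ and $he^s$ are two solutions, then
\begin{equation}\label{sigma}
\varsigma=\log\frac{\tr e^s+\tr e^{-s}}{2r}
\end{equation}
is also a subsolution. Note that $0\le\varsigma\le|s|$, and $\varsigma\to0$ implies $|s|\to0$.

\begin{definition}\label{defM}
For $h'=he^s$ put $m(h,h')=\tr(sK_h)+Q(h,h')$. If $(E,D'',h_0)$ is admissible, let $\cP$ be the set of metrics $h=h_0e^s$ with $|s|\in L^2(Y)$ and $Q(h_0,h)\in L^1(Y)$. The \emph{Donaldson functional} is
\[
M(h)=\int_Ym(h_0,h),\qquad h\in\cP .
\]
\end{definition}

Up to a factor of two, this is Simpson's expression \cite[\S5]{S1}. Our metrics are not mutually bounded, so we need a uniform bound on the boundary term in its first variation.

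\begin{lemma}\label{var}
For any metric $h_0$ and any smooth path $h_t$ with $k=h_t^{-1}\partial_th_t$,
\[
\partial_t\,m(h_0,h_t)=\tr(kK_{h_t})+\dv V,\qquad |V|\le C\,\delta(h_0,h_t)\,|k|_{h_t},
\]
where $C$ does not depend on the metrics.
\end{lemma}

\begin{proof}
Write $h_t=h_0e^{s}$. The density $m(h_0,h_0e^s)$ is a first order Lagrangian in $s$. Its Euler--Lagrange expression is $\tr(kK_{h_t})$ by \cite[\S5 and Lemma 7.1]{S1}. This is a local statement, since $s$ may be cut off away from the support of the variation. Hence the formula holds, with $V$ the boundary term obtained by integrating $\db(\partial_ts)$ by parts. Therefore
\[
|V|\le C\sum_{i,j}\frac{e^x-x-1}{x^2}\,|(D''s)_{ij}|\,|(\partial_ts)_{ij}| .
\]
In an $h_t$-orthonormal eigenbasis, $k$ has entries $x^{-1}(e^{x/2}-e^{-x/2})(\partial_ts)_{ij}$. The function
\[
\frac{e^x-x-1}{(e^{x/2}-1)(e^{x/2}-e^{-x/2})}
\]
is bounded on $\mathbb R$, as its limits at $-\infty$, $0$ and $+\infty$ are $0$, $1$ and $1$. The estimate follows from the Cauchy--Schwarz inequality.
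\end{proof}

\begin{example}\label{ex}
Let $X=\C/(\Z+i\Z)$ and $\Omega=\{\pm1\}^{\Z}$ with the uniform product measure, on which $k+il$ acts by the shift by $k$. On the leaf of $\xi\in\Omega$, take the line bundle of the divisor $\sum_{k,l}\xi_k\,[k+il]$. It has an equivariant metric with $K=\sum\xi_k\,b(z-k-il)$, where $b\geq 0$ is a bump function. It is admissible and has degree zero, and as a line bundle it is slope stable. Let $\tau\in C_c^\infty(\mathbb R)$ equal $1$ near $0$, and put
\[
s=-a\sum_k\xi_k\,\tau\big((\operatorname{Re}z-k)/R\big).
\]
By independence of the $\xi_k$, for large $R$ we have $M(h_0e^s)\le-C^{-1}a+Ca^2/R$. With $a=\sqrt R$ this tends to $-\infty$. So this line bundle is not semi-stable.
\end{example}

\section{Convergence Results}

We first show that minimizing sequences are Cauchy, then that the heat flow is minimizing, and finally that the limits are smooth. In the next two propositions $(E,D'',h_0)$ is an admissible Higgs bundle.

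\begin{proposition}\label{convex}
Let $h$ and $h'=he^s$ lie in $\cP$. Then the midpoint $h_{1/2}=he^{s/2}$ lies in $\cP$, and
\begin{equation}\label{second}
M(h)+M(h')-2M(h_{1/2})=\|\delta(h,h')\|^2 .
\end{equation}
If in addition $K_h\in L^2(Y)$, then
\begin{equation}\label{tangent}
M(h')-M(h)\ge\int_Y\tr(sK_h).
\end{equation}
\end{proposition}

\begin{proof}
Write $g_u=he^{us}$. By the triangle inequality, $|s|$ and the fibrewise distances from $h_0$ to the $g_u$ are bounded by a single function $\ell\in L^2(Y)$. Apply Lemma \ref{var} to the path $g_u$ twice, with base metrics $h_0$ and $h$. Subtracting and integrating in $u$ gives
\begin{equation}\label{cocycle}
m(h_0,g_u)-m(h_0,h)=m(h,g_u)+\dv W_u,
\end{equation}
\[
|W_u|\le C\ell\Big(\delta(h,h')+\int_0^1\delta(h_0,g_v)\,dv\Big).
\]
The function $m(h,g_u)$ is convex in $u$ and vanishes at $u=0$. Together with \eqref{basic}, this yields
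\begin{align}
&m(h_0,g_u)\le(1-u)\,m(h_0,h)+u\,m(h_0,h')+\dv(W_u-uW_1),\label{c1}\\
&m(h_0,h)+m(h_0,h')-2m(h_0,g_{1/2})=\delta(h,h')^2+\dv(W_1-2W_{1/2}).\label{c2}
\end{align}
We must show that the $W_u$ are integrable. On a plaque of $U_a\times T_a$ set
\begin{align*}
y&=\sup_u\int\chi_a^4\,Q(h_0,g_u)+\int\chi_a^4\,\delta(h,h')^2,\\
b&=\int_{U_a}\big(Q(h_0,h)+Q(h_0,h')+\ell^2+|K_{h_0}|^2\big).
\end{align*}
The number $y$ is finite by smoothness, and $b$ is integrable over $T_a$. Since $\delta^2\le Q$ and $|\nabla\chi_a^4|\le C\chi_a^2$, we have $|\int\chi_a^4\dv W_u|\le C\sqrt{yb}$. So \eqref{c1} and \eqref{c2} give $y\le Cb+C\sqrt{yb}$, and hence $y\le Cb$.

It follows that $g_u\in\cP$, that $\delta(h,h')\in L^2$, and that $|W_u|\in L^1$. Now Lemma \ref{stokes} turns \eqref{c2} into \eqref{second}. If $K_h\in L^2$, then \eqref{cocycle} shows that $-\dv W_1$ is bounded below by the integrable function $\tr(sK_h)-m(h_0,h')+m(h_0,h)$. Lemma \ref{stokes} then gives \eqref{tangent}.
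\end{proof}

\begin{proposition}\label{flow}
The Donaldson heat flow has a solution $h_t\in\cP$ for all $t\ge0$, starting at $h_0$. It satisfies
\[
M(h_t)=-\int_0^t\|K_\tau\|^2\,d\tau,\qquad \|G_t\|=\tfrac12\|K_t\|,\qquad \lim_{t\to\infty}M(h_t)=\inf_{\cP}M .
\]
\end{proposition}

\begin{proof}
We construct the flow by exhaustion, as in \cite{S1,NR}. Let $e^{t\Delta}$ be the heat semigroup of the leaves. Its kernel is symmetric and has mass one, and the transverse measure is invariant. So it is a contraction of $L^2(Y)$. Put $f=|K_0|$. The leaves have at most exponential volume growth, so invariance of the measure also shows that $f^2e^{-C\rho}$ is integrable on almost every leaf. Here $\rho$ is the distance from a point of the leaf. By the Gaussian upper bound for the heat kernel, $e^{t\Delta}f$ is locally bounded on such a leaf.

Exhaust the leaf by compact smooth domains $B_j$, taking the whole leaf if it is compact. On $B_j$, the flow with initial and boundary value $h_0$ has a solution $h^j_t$ for all time \cite[\S6]{S1}, \cite{D3}. Its tensor $K$ vanishes on the boundary for $t>0$, so the maximum principle gives $|K^j_t|\le e^{t\Delta}f$. Hence the fibrewise distance from $h_0$ to $h^j_t$ is at most
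\[
w=\int_0^te^{\tau\Delta}f\,d\tau .
\]
Define $w_j$ in the same way, using the Dirichlet semigroup of $B_j$. Then $w-w_j$ solves the heat equation on $B_j$, with initial value $0$ and boundary value $w$. For the solutions on any two domains containing $B_j$, the function \eqref{sigma} therefore satisfies
\[
\varsigma\le2(w-w_j)\qquad\text{on }B_j .
\]
Since $w_j$ increases to $w$ locally uniformly, the $h^j_t$ converge locally uniformly. Their limit does not depend on the exhaustion, and so it is measurable on $Y$. By the interior estimates of \cite[\S6]{S1}, it is a smooth solution. It satisfies $\|K_t\|\le\|K_0\|$.

Next we show that $h_t\in\cP$. Write $h_t=h_0e^{s_t}$, so that $|s_t|\le\int_0^t|K_\tau|\,d\tau\in L^2(Y)$. Lemma \ref{var} gives
\begin{equation}\label{mt}
m(h_0,h_t)=-\int_0^t|K_\tau|^2d\tau+\dv\int_0^tV_\tau\,d\tau,\qquad|V_\tau|\le C\delta(h_0,h_\tau)|K_\tau| .
\end{equation}
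Fix $T$. On a plaque set
\[
y=\sup_{t\le T}\int\chi_a^4\,Q(h_0,h_t),\qquad b=\int_{U_a}|K_0|^2+\int_0^T\!\!\int_{U_a}|K_t|^2 .
\]
Then \eqref{mt} gives $y\le C_Tb+C_T\sqrt{yb}$, so $y\le C_Tb$. Thus $h_t\in\cP$, and Lemma \ref{stokes} applied to \eqref{mt} proves the formula for $M(h_t)$.

For the curvature, we may assume $n\ge2$. Let $z(t)=\int\chi_a^4|G_t|^2$ on a plaque. Since $|\nabla^2\chi_a^4|\le C\chi_a^2$, equations \eqref{CW} and \eqref{trans} give
\[
z(t)\le z(0)+\int_{U_a}|K_t|^2+C\int_0^t\Big(z(\tau)+\int_{U_a}|K_\tau|^2\Big)d\tau .
\]
Apply Gronwall's inequality and then integrate over $T_a$. This shows that $\|G_t\|$ is bounded on bounded time intervals. So $\int_0^t\tr(K_\tau G_\tau)\,d\tau$ is integrable on $Y$. By \eqref{trans} and Lemma \ref{stokes}, condition \eqref{ch2} is preserved along the flow. By \eqref{CW}, this means that $\|G_t\|=\frac12\|K_t\|$.

Finally, fix $h'\in\cP$ and write $h'=h_te^{v_t}$. The first variation of distance gives $\partial_t|v_t|^2=2\tr(v_tK_t)$. By \eqref{tangent} and the monotonicity of $M(h_t)$,
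\[
\|v_T\|^2-\|v_0\|^2\le2\int_0^T\big(M(h')-M(h_t)\big)\,dt\le2T\big(M(h')-M(h_T)\big).
\]
Hence $M(h_T)\le M(h')+\|v_0\|^2/(2T)$, which proves the last assertion.
\end{proof}

A Cauchy sequence of pairs has a limit whose coefficients are, a priori, only in $L^2$. The next proposition shows that the limits we need are harmonic bundles.

\begin{proposition}\label{reg}
Let $P_j$ be a Cauchy sequence of pairs of finite energy. Suppose that for each $a$ there are pairs $P_j^a$ with $\dist(P_j,P_j^a)\to0$, which along a subsequence have the following properties on $U_a\times T_a$:
\begin{enumerate}
\item[(a)] they are smooth on the plaques and satisfy $d_A^*\psi=0$;
\item[(b)] their curvatures $D^2$ tend to zero in $L^2(U_a\times T_a)$;
\item[(c)] on almost every plaque $\sup_{U_a'}|\psi|^2\le C\int_{U_a}|\psi|^2$, where $C$ may depend on the plaque but not on $j$.
\end{enumerate}
Then $P_j$ converges to a harmonic bundle.
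\end{proposition}

\begin{proof}
Choose a subsequence whose consecutive distances are summable, and compose unitary isomorphisms which nearly realize them. This places the pairs on a single Hermitian bundle, where they converge in $L^2(Y)$ to a pair $P=(A,\psi)$ of finite energy. The whole sequence converges to $P$ in $\dist$, and so does $P_j^a$.

Fix $a$, and denote the data of $P_j^a$ by $D_j$, $A_j$, $\psi_j$. Pass to a further subsequence. On almost every plaque $B=U_a'$ there are then unitary $W^{1,2}$ gauge transformations $u_j$ with
\[
u_jD_ju_j^{-1}\to D\ \text{ in }L^2(B),\qquad D_j^2\to0\ \text{ in }L^2(B),\qquad\sup_j\sup_B|\psi_j|<\infty .
\]
For $p\in B$, let $g_j^p$ be the frame obtained from a unitary frame at $p$ by $D_j$-parallel transport along straight segments. Since $A_j$ is unitary and $\psi_j$ is bounded, $g^p_j$ and its inverse are bounded independently of $j$ and $p$. The usual formula for a radial gauge gives
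\[
|D_jg_j^p|(q)\le C\int_0^1|D_j^2|\big((1-\tau)p+\tau q\big)\,d\tau .
\]
Square this and integrate over $p$ and $q$. One of $\tau$ and $1-\tau$ is at least $1/2$, so a change of variables bounds the result by $C\int_B|D_j^2|^2$. We can therefore choose points $p_j$ such that $g_j=g_j^{p_j}$ satisfies $D_jg_j\to0$ in $L^2(B)$.

The matrices $u_jg_j$ are now bounded in $W^{1,2}(B)$. A subsequence converges weakly and almost everywhere to a matrix $g$. This matrix is bounded, has bounded inverse, and satisfies $Dg=0$. Let $H=g^*g$ be the metric in this flat frame. Then $H^{-1}dH=-2g^{-1}\psi g$, so $H$ is Lipschitz. By (a),
\[
|d^*(g_j^{-1}\psi_jg_j)|\le C|D_jg_j| .
\]
Since $g_j^{-1}\psi_jg_j\to g^{-1}\psi g$ in $L^2(B)$, we obtain $d^*(H^{-1}dH)=0$ weakly. A Lipschitz solution of this harmonic map equation is smooth.

Any two such frames differ by a constant matrix. We choose them measurably in the plaque, by the Jankov--von Neumann selection theorem. On overlaps of flow boxes, the frames differ by matrices which are locally constant along leaves. Thus $P$ is isomorphic, by a unitary map of class $W^{1,2}_{loc}$, to a flat bundle with a smooth harmonic metric.

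It remains to show that $(D'')^2=0$. This is the argument of Sampson \cite{Sa}, in the foliated form used by Gromov \cite{G}. Flatness and $d_A^*\psi=0$ give $\Lambda\db_A\theta=0$, which suffices if $n=1$. For $n\ge2$ they give
\[
\partial\db\tr(\theta\wedge\theta^*)\wedge\frac{\omega^{n-2}}{(n-2)!}=-\big(|\db_A\theta|^2+2|\theta\wedge\theta|^2\big)\,dv .
\]
Since $\theta\in L^2(Y)$, Lemma \ref{stokes} shows that the right side vanishes. By flatness, $\db_A^2=-\theta^*\wedge\theta^*=0$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) By \eqref{basic} and \eqref{flat}, the midpoint of two metrics of finite energy has finite energy, and
\[
\|\delta(h,h')\|^2=2\big(\|\psi_h\|^2+\|\psi_{h'}\|^2-2\|\psi_{h_{1/2}}\|^2\big).
\]
So every minimizing sequence $h_j$ is Cauchy in $\dist$, and any two such sequences are asymptotic.

In a flat frame on a plaque, $h_j$ is a map to $GL_r(\C)/U(r)$, which is complete, simply connected and nonpositively curved. On each plaque of $U_a\times T_a$, replace it by the energy minimizing map with the same boundary values. This map is unique, continuous up to the boundary and smooth inside, and it satisfies (c) \cite{HKW,ES}. The resulting metrics $h^a_j$ are again minimizing, so they are asymptotic to $h_j$. Properties (a) and (b) are clear, and Proposition \ref{reg} applies.

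(ii) By \eqref{second}, minimizing sequences for $M$ are Cauchy, and any two are asymptotic. By Proposition \ref{flow}, the metrics $h_{t_j}$ form such a sequence whenever $t_j\to\infty$, and $\int_0^\infty\|K_t\|^2dt<\infty$. We check the hypotheses of Proposition \ref{reg}, taking $P_j^a=P_j$ to be the pair of $h_{t_j}$. Property (a) follows from $\db\theta=0$ and the K\"ahler identities. The parabolic mean value inequality for $|K|$, on a slightly larger flow box, gives
\[
\int_{T_a}\sup_{U_a}|K_t|^2\le C\int_{t-1}^t\|K_\tau\|^2\,d\tau\longrightarrow0 .
\]
Hence $\|G_t\|=\frac12\|K_t\|\to0$, which is (b). Moreover, along a subsequence, $\sup_{U_a}|K_{t_j}|$ is bounded on almost every plaque. Then (c) follows from \eqref{bochner} and the elliptic mean value inequality.

(iii) Let $h$ be the metric of a harmonic bundle. Since $G=0$, the Higgs bundle is admissible, and $M=\int_YQ\ge0$ is minimized at $h$. We must show that $h$ also minimizes the energy on the flat bundle.

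Let $h'=he^s$ have finite energy, and suppose first that $s$ is bounded. Since $d_A^*\psi_h=0$, the function $\langle\psi_h,d_As\rangle$ is the divergence of an integrable vector field. By \eqref{flat}, it is at least $|\psi_h|^2-|\psi_{h'}|^2$. So Lemma \ref{stokes} gives $\|\psi_h\|\le\|\psi_{h'}\|$.

In general, replace $s$ by $\min(1,R/|s|)\,s$. By convexity of the distance in $GL_r(\C)/U(r)$, the new metric is a Lipschitz function of $(h,h')$, with constant independent of $R$. Its energy density is therefore at most $C(|\psi_h|^2+|\psi_{h'}|^2)$, and it equals $|\psi_{h'}|^2$ where $|s|<R$. Letting $R\to\infty$ and using dominated convergence completes the proof.
\end{proof}

The notation $\Gr$ is justified as follows. If $S\subset E$ is a flat subbundle, then
\[
\Gr(E)=\Gr(S)\oplus\Gr(E/S).
\]
Indeed, every metric satisfies $|\psi|^2=|\psi_S|^2+|\psi_{E/S}|^2+\frac12|b|^2$, where $b$ is the off-diagonal block of $D$. By the truncation just used, each term of a minimizing sequence on $S$ or $E/S$ can be taken at bounded distance from a fixed induced metric. For their direct sum, $b$ remains in $L^2$. Multiplying the metric on $S$ by a small constant makes $\|b\|$ as small as we like, and this produces a minimizing sequence on $E$ with the stated limit.

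\section{Construction of the deformation}

Let $P=(E,\db+\theta,h_0)$ be a harmonic bundle, with class of metrics $\cP$ and Donaldson functional $M$. We write $t=e^\sigma$, and for $h\in\cP$ we define
\[
F(\sigma,h)=M(h)+2(e^{2\sigma}-1)\|\theta\|_h^2,\qquad\varphi(\sigma)=\inf_{h\in\cP}F(\sigma,h).
\]

\begin{lemma}\label{scale}
The Higgs bundle $(E,\db+e^\sigma\theta,h_0)$ is admissible and semi-stable. Its class of metrics is $\cP$, and its Donaldson functional differs from $F(\sigma,\cdot)$ by a constant.
\end{lemma}

\begin{proof}
Since $K=0$ for $P$, inequality \eqref{bochner} and Lemma \ref{stokes} show that $[\theta,\theta^*]\in L^2(Y)$. The curvature of the rescaled bundle is $(e^{2\sigma}-1)[\theta,\theta^*]$. The trace of its square vanishes pointwise, because $\theta\wedge\theta=0$. So the rescaled bundle is admissible.

The Higgs field $e^\sigma\theta$ contributes $2e^{2\sigma}\sum(e^x-x-1)|\theta_{ij}|^2$ to $Q(h_0,h)$. Hence $\cP$ does not depend on $\sigma$. It contributes $2e^{2\sigma}\sum x|\theta_{ij}|^2$ to $\tr(sK_{h_0})$. Its total contribution to $m(h_0,h)$ is therefore $2e^{2\sigma}(|\theta|_h^2-|\theta|^2_{h_0})$, which identifies the functional.

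Put $z=\|\theta\|_h$ and $z_0=\|\theta\|_{h_0}$. Keeping only the $(1,0)$ part in $\delta$, we find
\[
M(h)=\int_YQ(h_0,h)\ge\|\delta(h_0,h)\|^2\ge2(z-z_0)^2 .
\]
Thus $z$ is finite, and $F(\sigma,h)\ge2e^{2\sigma}z^2-4z_0z$ is bounded below.
\end{proof}

By Theorem \ref{main}, the points $P_t\in\cH$ are now defined, and $P_1=P$. For $\eta>0$ set
\[
\epsilon(\sigma,\eta)=\varphi(\sigma)+\varphi(\sigma-2\eta)-2\varphi(\sigma-\eta).
\]

\begin{proposition}\label{path}
The function $\varphi$ is convex and differentiable, and $\frac12\varphi'(\sigma)$ is the energy of $P_{e^\sigma}$. Moreover
\begin{align}
\dist(P_{e^\sigma},P_{e^{\sigma-2\eta}})^2&\le\epsilon(\sigma,\eta),\label{cont}\\
\dist(P_{e^\sigma},e^{i\beta}P_{e^\sigma})^2&\le C(\beta,\eta)\,\epsilon(\sigma,\eta).\label{rot}
\end{align}
\end{proposition}

\begin{proof}
Let $h$ and $h'=he^s$ lie in $\cP$. We compute the second difference of $F$ along the path $(\sigma-2u\eta,\,he^{us})$, at $u=0,\frac12,1$. The second difference of $\|\theta\|^2_{he^{us}}=\int_Y\sum e^{ux}|\theta_{ij}|^2$ is $\|(e^{\ad s/2}-1)\theta\|^2$. So by \eqref{second}, that of $M-2\|\theta\|^2$ is $2\|\Phi(\ad s)\db s\|^2$. The remaining term of $F$ is $2e^{2\sigma}\int_Y\sum e^{u(x-4\eta)}|\theta_{ij}|^2$. Altogether, with norms taken in $h$,
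\begin{equation}\label{joint}
\begin{split}
F(\sigma,h)+F(\sigma-2\eta,h')&-2F(\sigma-\eta,h_{1/2})\\
&=2\|\Phi(\ad s)\db s\|^2+2\|(e^{\ad s/2-2\eta}-1)\,e^\sigma\theta\|^2 .
\end{split}
\end{equation}
The right side is the squared $L^2$ distance between the pair of $(\db+e^\sigma\theta,h)$ and the pair of $(\db+e^{\sigma-2\eta}\theta,h')$, the latter transported by $e^{s/2}$.

Let $h$ and $h'$ run through minimizing sequences for $F(\sigma,\cdot)$ and $F(\sigma-2\eta,\cdot)$. The left side of \eqref{joint} has upper limit at most $\epsilon(\sigma,\eta)$. This proves \eqref{cont}, and shows that $\epsilon\ge0$. As $\varphi$ is finite, nondecreasing and midpoint convex, it is convex.

Let $\mathcal E$ be the energy of $P_{e^\sigma}$. It is the limit of $2e^{2\sigma}\|\theta\|_h^2$ along a minimizing sequence for $F(\sigma,\cdot)$. Evaluating $F(\sigma+\tau,\cdot)$ on this sequence gives
\[
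\varphi(\sigma+\tau)\le\varphi(\sigma)+(e^{2\tau}-1)\,\mathcal E\qquad\text{for all }\tau\in\mathbb R .
\]
A convex function touched from above by a smooth function is differentiable at the point of contact. Hence $\varphi'(\sigma)=2\mathcal E$.

For \eqref{rot}, consider the unitary gauge transformation $v=\exp(i\beta s/4\eta)$ of $(E,h)$. The difference
\[
v(\db+e^\sigma\theta)v^{-1}-(\db+e^{i\beta}e^\sigma\theta)
\]
has entries
\[
-\frac{e^{i\beta x/4\eta}-1}{x}\,(\db s)_{ij}+\big(e^{i\beta x/4\eta}-e^{i\beta}\big)e^\sigma\theta_{ij}.
\]
For all real $x$, with $C$ depending only on $\beta$ and $\eta$,
\[
|e^{i\beta x/4\eta}-1|\le C|e^{x/2}-1|,\qquad|e^{i\beta x/4\eta}-e^{i\beta}|\le C|e^{x/2-2\eta}-1| .
\]
So the squared norm of the difference is at most a constant times \eqref{joint}. Rotation by $e^{i\beta}$ preserves $\dist$. Passing to the limit along the minimizing sequences therefore gives \eqref{rot}.
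\end{proof}

Suppose now that $Y$ is a suspension, and fix $z_0\in\tilde X$. Let $\mathcal Z$ be the space of isomorphism classes of harmonic bundles on $\tilde X$, with no condition on the energy. Equivalently, $\mathcal Z$ consists of the pluriharmonic maps $H:\tilde X\to GL_r(\C)/U(r)$ with $H(z_0)=I$, modulo $U(r)$. It is a Polish space under local smooth convergence, and laws are $\Gamma$-invariant probability measures on $\mathcal Z$.

Fix $\beta$ with $\beta/2\pi$ irrational, and a small ball $B$ about $z_0$ which embeds in $X$. For $\zeta\in\mathcal Z$, let $d(\zeta)$ be the distance between the restrictions of $\zeta$ and $e^{i\beta}\zeta$ to $B$. It is defined like $\dist$, with $L^2(B)$ in place of $L^2(Y)$. The function $d$ is continuous. If a harmonic bundle $P'$ on $Y$ has law $\nu$, then
\begin{equation}\label{law}
\int_{\mathcal Z}d^2\,d\nu\le\dist(P',e^{i\beta}P')^2 .
\end{equation}

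\begin{lemma}\label{vhs}
If $d(\zeta)=0$, then $\zeta$ is a polarized complex variation of Hodge structure.
\end{lemma}

\begin{proof}
A minimizing sequence of unitary gauge transformations is bounded in $W^{1,2}(B)$. A weak limit $v$ is unitary and intertwines the flat connections of $\zeta$ and $e^{i\beta}\zeta$. Since $\tilde X$ is simply connected, $v$ extends to an isomorphism of flat bundles on $\tilde X$. Pluriharmonic metrics are real analytic, so $v$ is unitary everywhere. Separating Hermitian and skew-Hermitian parts gives $d_Av=0$ and $v\theta v^{-1}=e^{i\beta}\theta$.

We conclude as in \cite[Lemma 4.1]{S2}. The eigenbundles of $v$ are orthogonal and $A$-parallel, and $\theta$ multiplies the eigenvalue by $e^{i\beta}$. As $e^{i\beta}$ is not a root of unity, the eigenbundles can be grouped into a $\Z$-grading which $\theta$ lowers by one. A harmonic bundle with such a grading is a polarized complex variation of Hodge structure.
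\end{proof}

\begin{proof}[Proof of Theorem \ref{ubiq}]
Lemma \ref{scale} gives admissibility and semi-stability. Since $\varphi$ is continuous, \eqref{cont} shows that $t\mapsto P_t$ is continuous. The energy $\frac12\varphi'$ is nondecreasing and nonnegative, so it has a limit as $\sigma\to-\infty$. Hence
\[
\epsilon(\sigma,1)\le\varphi'(\sigma)-\varphi'(\sigma-2)\longrightarrow0,
\]
and \eqref{rot} gives $\dist(P_t,e^{i\beta}P_t)\to0$ for every $\beta$.

Let $Y$ be a suspension, and let $\nu_t$ be the law of $P_t$. For $t\le1$, the $\nu_t$-expectation of the energy on the ball of radius $R$ about $z_0$ is at most $C_R$ times the energy of $P$. By the interior estimates for harmonic maps \cite{ES}, any choice of bounds on these energies for $R=1,2,\dots$ defines a compact subset of $\mathcal Z$. Markov's inequality now shows that the $\nu_t$ are tight. If $\nu$ is a limit law as $t\to0$, then \eqref{law} and the continuity of $d\ge0$ give $\int d^2\,d\nu=0$. Lemma \ref{vhs} completes the proof.
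\end{proof}

We end with the analogue for cocycles of a property of the energy that goes back to Hitchin \cite{H}.

\begin{corollary}
Let $Y$ be a suspension, and let $P\in\cH$ be a local minimum of the energy. Then $P$ is a polarized complex variation of Hodge structure on $\tilde X\times\{\xi\}$ for almost every $\xi\in\Omega$.
\end{corollary}

\begin{proof}
The path $P_t$ is continuous and its energy is nondecreasing. So $\varphi'$ is constant on some interval $[-2\eta,0]$, and $\epsilon(0,\eta)=0$. By \eqref{rot} we have $\dist(P,e^{i\beta}P)=0$. The claim follows from \eqref{law} and Lemma \ref{vhs}.
\end{proof}

\end{document}
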